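\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{proposition}[defn]{Proposition}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Rric}{\mathcal{R}^{\mathrm{pRc}}}
\newcommand{\Rpsc}{\mathcal{R}^{\mathrm{psc}}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\inddiff}{\mathrm{inddiff}}
\newcommand{\Tf}{T^{\mathrm{fib}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The index difference on the space of Ricci-positive metrics}
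\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21, 53C27, 57R20, 57R65, 58D17}

\begin{abstract}
Let $W_g^{2n}=\sharp^g(S^n\times S^n)$. We prove that the index difference
$\pi_k(\Rric(W_g^{2n}))\to KO_{2n+k+1}$ on the space of metrics of positive
Ricci curvature is rationally surjective for every $g\geq 0$, every $n\geq 6$
and all $k\geq 1$ in a range that grows quadratically with $n$. The same holds
for every spin manifold of dimension at least $11$ with a core metric, and in
particular for spheres.
\end{abstract}
\maketitle

\section{Introduction}

For a closed smooth $d$-manifold $M$, write $\Rric(M)\subset\Rpsc(M)$ for the
spaces of Riemannian metrics of positive Ricci curvature (pRc) and of positive
scalar curvature (psc), topologised by smooth convergence. When $M$ is spin,
Hitchin's index difference \cite{Hitchin} gives homomorphisms
\begin{equation}\label{eq:inddiff}
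(\inddiff_{g_0})_*:\pi_k(\Rpsc(M),g_0)\to KO_{d+k+1}.
\end{equation}
Botvinnik, Ebert and Randal-Williams \cite{BERW} showed that they are rationally
surjective if $d\geq 6$. The target is infinite exactly when
$d+k+1\equiv 0\pmod 4$. For such $k\geq 1$, the map \eqref{eq:inddiff} is, up to
a nonzero factor, the evaluation of an \emph{index class}
$\iota_k\in H^k(\Rpsc(M);\bQ)$.

We ask how much of this survives on $\Rric(M)$. In degree zero, Wraith
\cite{Wraith} found infinitely many path components for the homotopy spheres of
dimension $4m-1\geq 7$ that bound parallelisable manifolds, and Burdick
\cite{Bu3} and Dessai \cite{Dessai} extended this to large classes of manifolds.
The groups $KO_{d+k+1}=\bZ/2$ are hit for all pRc spin manifolds with $d\geq 6$,
by Crowley, Schick and Steimle \cite{CSS}.

Rational classes of positive degree were found by Botvinnik, Ebert and Wraith
\cite{BEW}. Let $W_g^{2n}=\sharp^g(S^n\times S^n)$, and let $M=N\sharp W_g^{2n}$
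be a pRc spin manifold, where $n\not\equiv 3\pmod 4$ and $n$ and $g$ are large
(at least $10$ and $13$). They proved that $H^j(\Rric(M);\bQ)\neq 0$ for some
$1\leq j\leq 7$. Frenck and Reinhold \cite{FR} obtained conclusions of this kind
for $g\geq 1$ and in all dimensions $d\geq 10$. In general these arguments leave
the degree undetermined, and they do not show that an index class is nonzero.

So far, $\iota_k$ has been detected on $\Rric(M)$ through the orbit map of
$\Diff(M)$. This was done by Krannich, Kupers and Randal-Williams \cite{KKRW}
for $\mathbb{H}P^2$, and by Frenck \cite{Frenck} for simply connected spin
manifolds with a nonzero rational Pontrjagin class, in a range of degrees below
$d$; see also \cite{MS}. That method has two limits. The class $\iota_k$
vanishes on the image of $\pi_k(\Diff(M))$ if the rational Pontrjagin classes of
$M$ are trivial \cite[Proposition 1.9]{HSS}, as they are for $S^d$ and
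$W_g^{2n}$. It also vanishes there for every $M$ once $k\geq 2d$
\cite[Lemma 2.3]{Wiemeler}.

We pass both limits by constructing families of pRc metrics directly. In place
of a condition on the genus or on the Pontrjagin classes, we use the following
geometric condition, whose name is borrowed from \cite{Bu3}.

\begin{defn}\label{def:socket}
A closed connected manifold $M^d$ \emph{admits sockets} if for each $\nu>0$ the
complement of the interior of an embedded disc $D^d\subset M$ carries a pRc
metric which induces the unit round metric on $\partial D^d$, and whose boundary
has principal curvatures $\geq-\nu$.
\end{defn}

A metric of this kind with positive principal curvatures is a \emph{core metric}
\cite{Perelman,Bu1}. No simply connected pRc manifold is known to lack one; see
\cite[\S 1]{Reiser}.

\begin{MainThm}\label{mainthm}
Let $M$ be a spin manifold of dimension $d\geq 11$ which admits sockets.
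Consider the degrees $k$ with $d+k+1\equiv 0\pmod 4$ and
\begin{equation}\label{eq:range}
1\leq k\leq\max\bigl\{d-7,\ \tfrac16(d-12)^2\bigr\}.
\end{equation}
\begin{enumerate}
\item[{\rm (1)}] There is a metric $g_0\in\Rric(M)$ such that
\[
(\inddiff_{g_0})_*:\pi_k(\Rric(M),g_0)\to KO_{d+k+1}\cong\bZ
\]
is nonzero for all these $k$. If $M=S^d$, one can take the round metric.
\item[{\rm (2)}] The classes $\iota_k$ in these degrees generate a free
graded-commutative subalgebra of $H^*(\Rric(M);\bQ)$.
\item[{\rm (3)}] For each $\varepsilon>0$ and all $d\geq d(\varepsilon)$, the
upper bound in \eqref{eq:range} can be replaced by $(\frac12-\varepsilon)d^2$.
\end{enumerate}
\end{MainThm}

For odd $d$, part (2) gives $H^{4i}(\Rric(M);\bQ)\neq 0$ for every $i\geq 0$.
The full analogue of \cite{BERW} would be part (1) for all $k$ and all pRc spin
manifolds with $d\geq 6$. We do not prove this. Note also that \cite{BEW,FR}
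need only a pRc metric on $N\sharp W_g^{2n}$, whereas we need sockets.

By work of Burdick \cite{Bu1,Bu2,Bu3} and Reiser \cite{Reiser}, the class of
manifolds with core metrics contains the spheres $S^q$, $q\geq2$, as well as
$\mathbb{C}P^q$, $\mathbb{H}P^q$ and $\mathbb{O}P^2$. It is closed under
connected sums, and under passing to total spaces of linear $S^q$-bundles with
$q\geq 2$. This supplies our examples.

\begin{corollary}\label{cor}
Theorem \ref{mainthm} applies to all spin manifolds of dimension $d\geq 11$
obtained by these operations. In particular, for all $n\geq 6$ and $g\geq 0$:
\begin{enumerate}
\item[{\rm (1)}] $H^k(\Rric(W_g^{2n});\bQ)\neq 0$ in each degree $k$ of Theorem
\ref{mainthm}. The lowest of these is $k=1$ for odd $n$ and $k=3$ for even $n$.
\item[{\rm (2)}] In the same degrees, $\pi_k$ of the observer moduli space
$\Rric(W_g^{2n})/\Diff_{x_0}(W_g^{2n})$ has an element of infinite order.
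\end{enumerate}
\end{corollary}

Here $\Diff_{x_0}$ is the group of diffeomorphisms fixing a tangent space. It
acts freely, and (2) follows from the homotopy sequence of the quotient map,
because $\iota_k$ vanishes on the image of the orbit map. For odd-dimensional
spheres, classes in the observer moduli space were constructed in \cite{BWW};
those do not lift to the space of metrics.

Our metrics live on the boundaries of families of plumbings, in the spirit of
the degree zero arguments of Carr \cite{Carr} and Wraith \cite{Wraith}. For the
linear part of the range we use essentially the plumbings of \cite{FR}. For the
quadratic part we twist them over Grassmannians. The boundaries are then
nontrivial sphere bundles, and we cancel two of them against each other, using a
theorem of Kupers and Randal-Williams \cite{KRW,KRW2}. This yields classes for
even-dimensional spheres, and a suspension theorem carries them to $M$.

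\section{Proofs}

Cohomology is rational unless stated otherwise, and $ds_q^2$ is the unit round
metric on $S^q$. Second fundamental forms refer to the outward normal. Families
are taken to be smooth; a finite parameter complex is thickened to a manifold
where necessary. The tangent bundle along the fibres is denoted by $\Tf$, and
``framed'' means stably framed.

\subsection{The index classes}\label{sec:index}

Let $g,g'$ be psc metrics on a closed spin $(4m-1)$-manifold $Y$. Gromov and
Lawson \cite[\S 4]{GL} define $i(g,g')\in\bZ$ as the index of the Dirac operator
on $Y\times\bR$ with cylindrical ends $g$ and $g'$. It is invariant under psc
isotopy and satisfies $i(g,g'')=i(g,g')+i(g',g'')$. If $g$ and $g'$ extend to
psc metrics with product collars on spin nullbordisms $Z$ and $Z'$, then
\begin{equation}\label{eq:relindex}
i(g,g')=\pm\hat A(Z\cup_Y-Z').
\end{equation}

We also need \emph{excision}. Suppose that $Y=Y_0\cup Y_1$, and that $g$ and
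$g'$ agree on $Y_1$ and are products near $\partial Y_1$. Then $i(g,g')$ does
not change when $Y_1$ is replaced by another psc spin manifold $Y_1'$ with the
same collar. To see this, glue the cylinders on $Y_0$, $Y_1$, $Y_1'$ to the
product of $\partial Y_1$ with a large hexagon of small curvature, and apply
\eqref{eq:relindex} to the two resulting psc metrics. The $\hat A$-genus of a
double is zero.

Now let $M^d$ be spin, $k\geq 1$ and $d+k+1=4m$. If $P$ is a closed framed
$k$-manifold, a map $y:P\to\Rpsc(M)$ and a sufficiently large metric on $P$
define a psc metric on $P\times M$. Take its index relative to the metric
defined by a constant map. By \eqref{eq:relindex} this is a bordism invariant of
$y$. It does not depend on the constant map, since a multiple of $P$ bounds. As
$\Omega^{\mathrm{fr}}_k(-)\otimes\bQ=H_k(-;\bQ)$, we have defined a class
$\iota_k\in H^k(\Rpsc(M))$.

By \cite{Ebert}, the index difference of $y:S^k\to\Rpsc(M)$ is the family index
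of the associated cylinders $M\times\bR$. Its integral over $S^k$ is the index on
the total space. Hence $\iota_k$ is a nonzero multiple of \eqref{eq:inddiff} on
$\pi_k$, and from now on we work with $\iota_k$ only.

\subsection{Ricci positive necks}

For a metric $dt^2+g_t$ on a cylinder over $F$, put $S=\frac12g_t^{-1}g_t'$.
Then
\begin{equation}\label{eq:ricci}
\begin{gathered}
\Ric(\partial_t,\partial_t)=-\tr(S'+S^2),\qquad
\Ric(\partial_t,\cdot)|_{TF}=\operatorname{div}S-d\tr S,\\
\Ric|_{TF}=\Ric(g_t)-g_t\bigl((S'+\tr(S)S)\,\cdot\,,\,\cdot\,\bigr).
\end{gathered}
\end{equation}
Call a metric \emph{piecewise pRc} if it is obtained by gluing compact pRc
manifolds along isometric boundary components, and the two second fundamental
forms at each seam have nonnegative sum. The next lemma is Perelman's gluing
theorem \cite{Perelman}; see \cite{BWW} for families and \cite{RW} for
semidefinite sums. We give a proof because we need both features at once.

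\begin{lemma}\label{lem:smooth}
A compact family of piecewise pRc metrics can be changed, in arbitrarily small
collars of the seams, to a family of smooth pRc metrics. In normal coordinates
$dt^2+g_t$, each $g_t$ is replaced by an average of the $g_s$, by the same
formula for all members. Members which were already smooth change arbitrarily
little in $C^2$.
\end{lemma}

\begin{proof}
Let the seam be $t=0$, and indicate one-sided limits by $\pm$. By assumption
$\Delta:=g'_--g'_+\geq 0$. Let $\varphi$ be a smooth even probability density
supported in $[-\delta,\delta]$ and nonincreasing in $|t|$. Put
$\vartheta(t)=\int_{-\infty}^t\varphi$, so that
$\vartheta(1-\vartheta)\leq\delta\varphi$. For $|t|\leq\delta$, the convolution
$\tilde g=\varphi*g$ satisfies
\[
\tilde g=g_0,\qquad \tilde g'=(1-\vartheta)g'_-+\vartheta g'_+,\qquad
\tilde g''=(1-\vartheta)g''_-+\vartheta g''_+-\varphi\Delta,
\]
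up to errors which are $O(\delta)$ together with their derivatives along $F$. In
\eqref{eq:ricci}, the mixed part is linear in $g'$ and the other parts are
quadratic in $g'$. The Ricci tensor of $dt^2+\tilde g_t$ is therefore
\[
(1-\vartheta)\Ric_-+\vartheta\Ric_++\tfrac12\varphi\,\hat\Delta
+\vartheta(1-\vartheta)Q+O(\delta),
\]
where $\hat\Delta=\Delta+\tr_{\tilde g}(\Delta)\,dt^2$ and
$Q=-\frac12\Delta g_0^{-1}\Delta+\frac14\tr(\Delta)\Delta-\frac14|\Delta|^2dt^2$.
Since $\Delta\geq0$, we have $Q\geq-C\hat\Delta$ for a uniform constant $C$. So
the Ricci tensor is positive for small $\delta$. For $|t|\geq\delta$, the
difference $\tilde g-g$ is $O(\delta)$ in $C^2$, and we return to $g$ with a
fixed cutoff function of $t$.
\end{proof}

The following form of ``isotopy implies concordance'' is a variant of
constructions in \cite{Perelman,CN,Bu2}.

\begin{lemma}\label{lem:neck}
Let $(h_s)_{s\in[0,1]}$ range over a compact family of paths of pRc metrics on a
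closed manifold $F$. There is $R>1$ such that, for all small $c>0$, the metrics
\begin{equation}\label{eq:neck}
c^{-2}dt^2+t\,h_{\log t/\log R}\qquad\text{on }[1,R]\times F
\end{equation}
are pRc. If the paths are constant near their ends, the principal curvatures are
$-c/2$ at $t=1$ and $c/(2R)$ at $t=R$.
\end{lemma}

\begin{proof}
Multiply the metric by $c^2$, and put $\epsilon=1/\log R$ and
$H=h_s^{-1}\partial_sh_s$. Then $S=(1+\epsilon H)/(2t)$. By \eqref{eq:ricci}
there are $\kappa,C>0$, independent of $c$ and of $\epsilon\leq 1$, such that
for unit vectors $X$ tangent to $F$
\[
\Ric(\partial_t,\partial_t)\geq\frac{\dim F-C\epsilon}{4t^2},\qquad
\Ric(X,X)\geq\frac{\kappa}{c^2t}-\frac{C}{t^2},\qquad
\Ric(\partial_t,X)^2\leq\frac{C\epsilon^2}{c^2t^3}.
\]
For small $\epsilon$ and $c$, the first two are at least $1/(4t^2)$ and
$\kappa/(2c^2t)$. Their product exceeds the third once $8C\epsilon^2<\kappa$.
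The last claim is immediate.
\end{proof}

We use these lemmas as follows. Let $C_0$ and $C_1$ be pRc manifolds with
boundary $F$, the boundary of $C_0$ being strictly convex. Let $h_s$ be a pRc
path, constant near its ends, from the boundary metric of $C_0$ to that of
$C_1$. Insert the neck \eqref{eq:neck} between them and multiply the metric of
$C_1$ by $R$. The result is piecewise pRc if $c$ is small and the principal
curvatures of $\partial C_1$, before scaling, are at least $-c/(2\sqrt R)$.
Lemma \ref{lem:smooth} then smooths it. Everything is natural under isometries,
so it applies fibrewise to bundles over a compact base.

Within psc metrics, the neck can be \emph{straightened}. Choose a compact
interval $J\subset(1,R)$ whose interior contains all times at which the path
moves. Deform the factor $t$ in \eqref{eq:neck} linearly to a positive function
which equals $1$ on $J$ and $t$ near the ends. For small $c$ the scalar
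curvature stays positive, since it tends to that of the slices as $c\to0$.

\subsection{The suspension theorem}

For psc metrics, the following way of raising the dimension is used in
\cite{BERW}. We write $\Omega\iota_{k+1}$ for the cohomology suspension of
$\iota_{k+1}$, a class of degree $k$ on the loop space.

\begin{theorem}\label{thm:suspension}
Let $M^d$, $d\geq 4$, be a spin manifold which admits sockets. For each map
$y:X\to\Omega(\Rric(S^{d-1}),ds^2_{d-1})$ from a finite complex, there is a map
$y':X\to\Rric(M)$ with
\[
(y')^*\iota_k=\pm y^*\Omega\iota_{k+1}
\]
for all $k\geq 1$ with $d+k+1\equiv0\pmod 4$. If $M=S^d$, constant loops can be
sent to the component of the round metric.
\end{theorem}

\begin{proof}
Make the loops constant near their ends and use them as the paths $h_s$. Let
$C_0$ be a spherical cap, smaller than a hemisphere, with boundary $ds^2_{d-1}$.
Choose $R$ and $c$. Then let $C_1$ be the complement of a disc in $M$, with a
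metric as in Definition \ref{def:socket} for $\nu=c/(2\sqrt R)$. Gluing defines
$y'$.

Let $P\to X$ be a map from a closed framed $k$-manifold. After straightening,
the metrics are independent of the parameter outside $J\times S^{d-1}$. By
excision we may replace the complement of $P\times J\times S^{d-1}$ in
$P\times M$ by a product cylinder. We obtain the metric on
$P\times S^1\times S^{d-1}$ defined by the adjoint map
$P\times S^1\to\Rric(S^{d-1})$. This proves the formula.

For $M=S^d$, let $C_1$ be a hemisphere. The constant loop gives a warped product
with concave warping function. Linear interpolation with the warping function of
a round metric is a path of piecewise pRc metrics, and we smooth this path
together with the family.
\end{proof}

\subsection{Families of plumbings}\label{sec:plumbing}

\begin{lemma}\label{lem:realise}
Let $(Y,Y_0)$ be a finite CW pair, $\zeta\to Y$ an oriented vector bundle of
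rank $q\geq3$, and $w\in\bigoplus_{0<2i<q}H^{4i}(Y,Y_0)$. Then there are an
integer $c\geq1$ and an oriented bundle $\zeta'$ of rank $q$ with
$\zeta'|_{Y_0}\cong\zeta|_{Y_0}$, $e(\zeta')=e(\zeta)$ and
$p(\zeta')=p(\zeta)+cw$.
\end{lemma}

\begin{proof}
The classes $p_i$ with $2i<q$, together with $e$ if $q$ is even, define a map
from $BSO(q)$ to a product $\Pi$ of integral Eilenberg--Mac\,Lane spaces. Its
homotopy fibre has finite homotopy groups. Let $z:Y\to\Pi$ be given by $\zeta$.
We may assume that $w$ is integral, so that it is a map $(Y,Y_0)\to(\Pi,0)$.

The map $Y\times\Pi\to\Pi$, $(y,x)\mapsto z(y)+cx$, is lifted to $BSO(q)$ over
$Y\times 0$. The obstructions to extending this lift, stage by stage in the
Moore--Postnikov tower, lie in the cohomology of $(Y\times\Pi,Y\times 0)$ with
finite coefficients. Multiplication by a prime $\ell$ on $\Pi$ induces zero on
$\tilde H^*(\Pi;\bZ/\ell)$, which is generated by Steenrod operations on the
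fundamental classes. So each obstruction vanishes after $c$ is replaced by a
multiple. Proceed to a stage above $\dim Y$ and restrict along
$(\mathrm{id},w)$.
\end{proof}

\begin{defn}
A tuple $(u,v,b,I)$ of positive integers, where $I=(a_1,\dots,a_r)$, is
\emph{admissible} if $u$ is odd, $v$ is even, $1\leq r\leq u+1$ and
\[
2a_i<u<4b,\qquad 2b<v\leq 4a_i\qquad\text{for all }i.
\]
Its \emph{type} is $(n,m)$, where $2n+1=u+v$ and $m=b+\sum a_i$.
\end{defn}

Fix such a tuple and note that $u\geq3$ and $v\geq4$. For $r\geq2$, let $G$ be
the Grassmannian of oriented $v$-planes in $\bR^{v+r-1}\subset\bR^{2n+1}$. For
$r=1$, let $G$ be a single such plane. Let $V$ be the tautological bundle,
$V^\perp$ its complement in $\bR^{2n+1}$, and $e=e(V)$. As $v$ is even, $H^*(G)$
is concentrated in even degrees. Moreover
\begin{equation}\label{eq:euler}
\langle e^{r-1},[G]\rangle\neq0.
\end{equation}
Indeed, for $r\geq 2$, projecting $r-1$ independent vectors of $\bR^{v+r-1}$ to
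$V$ gives a section of $V^{\oplus(r-1)}$ with exactly two zeros. At both, its
derivative is the natural isomorphism
$\mathrm{Hom}(V,\bR^{r-1})\cong V^{\oplus(r-1)}$, and they have the same sign
because $v$ is even. Put
\[
B=G\times\prod_{i=1}^rS^{4a_i-v},\qquad j=4b-u,\qquad
k=\dim(B\times S^j)=4m-2n-1.
\]
A factor $S^0$ is oriented as the boundary of an interval. Let $\sigma_i$ and
$\sigma$ generate $H^*(S^{4a_i-v},*)$ and $H^*(S^j,*)$. We omit pullbacks from
the notation.

Let $S^V$ be the fibrewise double of the disc bundle $D(V)$. Its hemispheres
$D_0(V)$ and $D_\infty(V)$ are centred at sections $0$ and $\infty$. Let $\mu_V$
be the class dual to the section $0$. It vanishes along $\infty$, and
$\mu_V^2=e\mu_V$. Applying Lemma \ref{lem:realise} over $B$, we get a bundle
$N\to S^V$ of rank $u$ with
\[
N|_\infty=V^\perp,\qquad p(N)=p(V^\perp)+c_1\mu_V\textstyle\sum_i\sigma_i,
\qquad c_1\neq0.
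\]
Put $U=N|_0$, and from now on work over $B\times S^j$. Since $u$ is odd, $\mu_U$
restricts to $e(U)=0$ on $D_0(U)$. So the lemma also gives a bundle
$\xi\to S^U$ of rank $v$, identified with $V$ on $D_0(U)$ and over $B\times*$,
with
\[
e(\xi)=e,\qquad p(\xi)=p(V)+c_2\mu_U\sigma,\qquad c_2\neq0.
\]
Both $D(N)|_{D_0(V)}$ and $D(\xi)|_{D_0(U)}$ are the fibre product
$D(V)\times D(U)$. Identifying them gives a bundle of plumbings
\[
W=D(N)\cup D(\xi)\longrightarrow B\times S^j.
\]
Its fibre is $S^v\times S^u$ minus an open disc, and $\partial W$ is an
$S^{2n}$-bundle. For $r=1$ this is essentially the construction in
\cite[\S 2.1]{FR}.

For a multiplicative sequence $K$, let $K_a\in\bQ$ be the coefficient of the
monomial $p_a$. Let $K_I$ be the coefficient of $z_1\cdots z_r$ in
$K(1+z_1+\dots+z_r)$, where $z_i$ is a variable of degree $4a_i$.

\begin{lemma}\label{lem:numbers}
There are a lift $\bar p\in 1+H^*(W,\partial W)$ of $p(\Tf W)$ and a number
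$\gamma\neq0$ such that $\langle K(\bar p),[W]\rangle=\gamma K_bK_I$ for every
multiplicative sequence $K$.
\end{lemma}

\begin{proof}
Let $\theta,\theta'\in H^*(W,\partial W)$ be dual to the cores $S^V$ and $S^U$.
They restrict to $e(N)=0$ and $\mu_V$ on $S^V$, and to $\mu_U$ and $e$ on $S^U$.
Put
\[
\bar p=\bigl(1+c_1\theta'\,p(V)\textstyle\sum_i\sigma_i\bigr)
\bigl(1+c_2\theta\sigma\,p(V)^{-1}\bigr).
\]
This restricts to $p(V)p(N)$ on $S^V$ and to $p(U)p(\xi)$ on $S^U$, as does
$p(\Tf W)$. Since $W$ is homotopy equivalent to the fibrewise wedge of the
cores, $\bar p$ lifts $p(\Tf W)$.

Now apply $K$ to both factors. The second becomes
$1+c_2\theta\sigma(K_b+\cdots)$, where the dots stand for classes of positive
degree from $G$. The first alone evaluates to zero on $[W]$, because
$\theta'|_{S^U}$ is pulled back from the base. Hence
\[
\langle K(\bar p),[W]\rangle=\pm c_2\bigl\langle\sigma\,(K_b+\cdots)\,
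K\bigl(1+c_1\mu_V\,p(V)\textstyle\sum_i\sigma_i\bigr),[S^V]\bigr\rangle.
\]
A term contributes only if it contains each $\sigma_i$. It then contains
$\mu_V^r=e^{r-1}\mu_V$. As $e^{r-1}$ has top degree on $G$, it can contain no
further factor $\mu_V$ and no other class of positive degree from $G$. What
remains is $\pm c_1^rc_2\langle e^{r-1},[G]\rangle K_bK_I$, and
\eqref{eq:euler} finishes the proof.
\end{proof}

\subsection{Metrics on the plumbings}

Let $X$ be the mapping cone of $B\times*\to B\times S^j$, so that
$X\simeq\Sigma^j(B_+)$.

\begin{proposition}\label{prop:metrics}
The bundle $\partial W$ extends to an oriented smooth $S^{2n}$-bundle $E\to X$
with a fibrewise pRc metric, such that the following hold.
\begin{enumerate}
\item[{\rm (1)}] The fibre over the cone point is $(S^{2n},ds_{2n}^2)$.
\item[{\rm (2)}] The metric on $\partial W$ is fibrewise psc isotopic to one
which extends to a fibrewise psc metric on $W$ with a product collar.
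\end{enumerate}
\end{proposition}

\begin{proof}
A metric on the base, a metric connection and an invariant metric on the fibre
define a \emph{connection metric} on a linear sphere or disc bundle. If base and
fibre are compact and pRc, it is pRc once the fibres are scaled down enough
\cite[9.70]{Besse}. This is uniform in compact families.

\emph{Step 1: the metric.} Put $V'=\xi|_\infty$. Fibrewise we have
$\partial W=C_0\cup_FC_1$, where $F=S(V)\times S(U)$ and
\[
C_0=S(\xi)|_{D_\infty(U)}\cong S(V')\times D(U),\qquad
C_1=S(N)|_{D_\infty(V)}\cong D(V)\times S(V^\perp).
\]
Let $\eta,\lambda>0$ be small. Give $C_1$ the product metric of a unit
hemisphere and a sphere of radius $\eta$. Give $D(U)$ the metric of a ball of
radius $\pi/6$ in the unit sphere, with lengths scaled by $2\eta$ and with $|x|$
proportional to the distance from the centre. Give $C_0$ the warped product
metric in which $S(V')\times\{x\}$ has radius $1+\lambda(|x|^2-1)$. Both pieces
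are pRc, $\partial C_0$ is strictly convex, and $\partial C_1$ is totally
geodesic.

Let $h_0$ and $h_1$ be the metrics which $C_0$ and $C_1$ induce on $F$, and let
$h_{1/2}=ds^2_{v-1}+\eta^2ds^2_{u-1}$ on $S(V)\times S(U)$. The metrics
$h_{1/2}$ and $h_1$ are connection metrics on $F=S(N)|_{S(V)}$. Their
connections $\nabla_0$ and $\nabla_\infty$ are the flat ones coming from the two
hemispheres. For small $\eta$, linear interpolation of the connections joins
them through pRc metrics. Likewise $h_0$ and $h_{1/2}$ are connection metrics
with flat connections on $F=S(\xi)|_{S(U)}$. We join them by shrinking the
fibres, interpolating the connections and expanding the fibres again.
Parametrise the whole path $h_s$ to be constant near $0$, $\frac12$ and $1$.
Inserting the neck gives a fibrewise piecewise pRc metric on $\partial W$.

\emph{Step 2: the extension over the cone.} We deform this metric over
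$B\times*$. The constants are chosen in the order $\eta$, $R$, $\lambda$, $c$,
for Steps 1 and 2 together.

Over $B\times*$ the two connections on $\xi$ agree. So the first half of the
path only rescales a factor, and we contract it to a constant path. Also $C_0$
is the disc bundle of $N|_{S(V)}$, and its metric is the connection metric of
$\nabla_0$, with the horizontal part slightly warped. Replace $\nabla_0$ by
$(1-\tau)\nabla_0+\tau\nabla_\infty$, both on $C_0$ and in the path. For small
$\eta$ and then small $\lambda$, the piece $C_0$ stays pRc. Its boundary stays
strictly convex, since horizontal and vertical lengths both increase outwards.

At $\tau=1$ the path is constant. The bundle is now
$S(V\oplus V^\perp)=B\times S^{2n}$, with a metric
$dt^2+f_1(t)^2ds^2_{v-1}+f_2(t)^2ds^2_{u-1}$ adapted to the splitting. Here $t$
denotes arc length, and $f_1,f_2$ do not depend on the point of $B$. The
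curvature operator of such a metric has the eigenvalues
\[
-f_i''/f_i,\qquad (1-f_i'^2)/f_i^2,\qquad -f_1'f_2'/(f_1f_2).
\]
On $C_0$ and on the neck, deform $f_1$ linearly to the constant $\sqrt R$. The
inequalities at the seams persist. On $C_0$ the metrics are within $O(\lambda)$
of pRc products. On the neck we have $f_1''\leq0$, $f_2''<0$ and $f_i'=O(c)$. So
all these metrics are piecewise pRc.

Now $f_1$ is concave and nonincreasing, and $f_2$ is concave and nondecreasing.
Interpolate linearly with the warping functions of the round metric on the same
interval. The curvature on each piece becomes positive at once, and we end at a
round metric on $S^{2n}$ which is independent of the point of $B$.

Apply Lemma \ref{lem:smooth} to the family of Step 1 and to this deformation
simultaneously. The final metrics are $C^2$-close to the round one, so we can
join them to it linearly and rescale. This defines $E$ and proves (1).

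\emph{Step 3: the psc extension.} Call a fibrewise psc metric on
$C_0\cup_FC_1$ \emph{fibred} if it has the following two properties. On $C_0$
and $C_1$, viewed as sphere bundles of $\xi$ and $N$, it is a connection metric
in which the radius $f$ of the fibres may vary over the base. Near $F$ it is the
product of an interval and round metrics on $S(V)$ and $S(U)$. Our metric becomes
fibred when we straighten the neck and count its two halves as parts of $C_0$
and $C_1$.

Any two fibred metrics are psc isotopic. Indeed, on a half with fibre $S^q$ we
have $q\geq2$ and
\[
\scal=\scal_{\mathrm{base}}+\frac{q(q-1)}{f^2}-2q\frac{\Delta f}{f}
-q(q-1)\frac{|df|^2}{f^2}-f^2\kappa,
\]
where $\kappa\geq0$ depends only on the base metric and the connection. Scaling
$f$ down increases this without bound. So on each half we can shrink the fibres,
interpolate all data linearly, and expand again. Throughout, the two boundary
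metrics are products of round spheres. We connect them by a long psc cylinder on
which the radii vary slowly. At the two ends of the isotopy this cylinder is a
product and can be contracted.

It remains to find one fibred metric which extends over $W$; compare
\cite{Carr}. A \emph{$\delta$-torpedo} is a rotationally symmetric psc disc with
a cylindrical end of radius $\delta$. We obtain these by scaling a fixed one and
prolonging the end to have length at least one. Give $D(V)\times D(U)$ the
product of two $\delta$-torpedoes. Give $D_\infty(U)$ a $1$-torpedo, followed by
a psc cylinder on which the radius decreases to $\delta$ and is then constant
for length one. Choose a connection on $\xi$ which is the product connection of
$V$ over this cylinder. Give $D(\xi)|_{D_\infty(U)}$ the connection metric with
$\delta$-torpedo fibres, and treat $D(N)|_{D_\infty(V)}$ in the same way. For
small $\delta$ these metrics are psc, and they fit together.

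Near the corner $F$, the result is the product of three quadrants of the plane
with two spheres of radius $\delta$. Round off the corner, and alter the planar
metric on a compact set so that the boundary has a product collar. This can be
done independently of $\delta$, so the metric is psc for small $\delta$. Its
boundary metric is fibred, which proves (2).
\end{proof}

\subsection{The detection theorem}

Let $\hat A$ and $L$ be the usual multiplicative sequences. In the notation of
Section \ref{sec:plumbing},
\begin{equation}\label{eq:linear}
\hat A_a=-(2\pi)^{-2a}\zeta(2a)<0,\qquad
L_a=(2/\pi)^{2a}(1-2^{1-2a})\zeta(2a)>0.
\end{equation}
The comparison of $\hat A$ and $L$ in case (1) below is as in \cite{HSS,FR}. In
case (2) we play the signature theorem against the vanishing of $p_m$ on vector
bundles of small rank, an idea of Weiss \cite{Weiss}.

\begin{theorem}\label{thm:detection}
Let $k=4m-2n-1\geq2$ and $\Gamma=\pi_k(B\Diff_\partial(D^{2n}))\otimes\bQ$.
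Assume one of the following.
\begin{enumerate}
\item[{\rm (1)}] $\Gamma=0$, and there is an admissible tuple of type $(n,m)$
with $r=1$.
\item[{\rm (2)}] $\dim\Gamma\leq1$, $m>n$, and there are two admissible tuples
of type $(n,m)$ with $r\geq2$ whose vectors
$(\hat A_b\hat A_I,L_bL_I)\in\bQ^2$ are linearly independent.
\end{enumerate}
Then $\iota_k$ is nonzero on $\pi_k(\Rric(S^{2n}),ds^2_{2n})$.
\end{theorem}

\begin{proof}
Index the one or two tuples by $i$. Proposition \ref{prop:metrics} gives a
bundle $E$ with a fibrewise pRc metric over $X=\bigvee_iX_i$. Each $X_i$ is a
suspension, so a nonzero multiple of $[B_i\times S^{j_i}]$ is the Hurewicz image
of some $x_i\in\pi_k(X_i)$.

We have $\Diff^+(S^{2n})\simeq SO(2n+1)\times\Diff_\partial(D^{2n})$ as spaces,
and $k$ is odd. Therefore $\pi_k(B\Diff^+(S^{2n}))\otimes\bQ\cong\Gamma$. Hence
there is a nontrivial integral combination $x$ of the $x_i$ such that $x^*E$ is
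trivial. After replacing $x$ by a multiple, there is a framed bordism $Q\to X$
from $x$ to $\coprod_iP_i$. Here $P_i\to B_i\times S^{j_i}$ is a closed framed
manifold representing $l_i$ times the fundamental class, and the $l_i$ are not
all zero. A trivialisation of $x^*E$ turns its fibrewise metric into an element
$y\in\pi_k(\Rric(S^{2n}),ds^2_{2n})$.

Let $Z\to Q$ be the pullback of $E$, and $W_i'\to P_i$ that of $W_i$. Form the
closed $4m$-manifold
\[
Y=\Bigl(\coprod_iW'_i\Bigr)\cup Y_0,\qquad Y_0=Z\cup(S^k\times D^{2n+1}).
\]
The $j_i$ are odd and the components of $B_i$ are simply connected, so
$H^2(E;\bZ/2)=0$. Thus $Z$ is spin. Its spin structure extends to $Y$, since the
pairs $(W_i',\partial W_i')$ and $(D^{2n+1},S^{2n})$ are $2$-connected. Fibrewise
psc metrics give psc metrics on total spaces when the base is enlarged. So by
Proposition \ref{prop:metrics}(2), the metric which $y$ defines on
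$S^k\times S^{2n}$ extends to a psc metric on $Z\cup\coprod_i W_i'$. The metric of
the constant family extends over $S^k\times D^{2n+1}$. By \eqref{eq:relindex},
\[
\langle\iota_k,y\rangle=\pm\hat A(Y).
\]

The signature of $Y$ is zero. To see this, attach the mapping cylinder of
$Z\to Q$ to $Y\times[0,1]$. This is a topological bordism from $Y$ to a union of
bundles over the $P_i$ and $S^k$. Their fibres are closed of dimension $2n+1$,
and the monodromy on rational cohomology is trivial. Such bundles have signature
zero by \cite{CHS}.

Next we compute Pontrjagin numbers. The reduced cohomology of $X$ lies in odd
degrees. By the Gysin sequence, the even cohomology of $E$ injects into that of
a fibre, so $p(\Tf E)=1$. As $H^*(Y_0,Z)$ lies in degrees $2n+1$ and $4m$, we get
$p_a(Y_0)=0$ for $0<a<m$. For these $a$, the class $p_a(Y)$ therefore lifts to
$H^*(Y,Y_0)=\bigoplus_iH^*(W'_i,\partial W'_i)$. A product of two or more
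relative classes depends only on their absolute images. So the decomposable
Pontrjagin numbers of $Y$ can be computed with the lifts of Lemma
\ref{lem:numbers}. For every multiplicative sequence $K$ this gives
\begin{equation}\label{eq:genus}
K(Y)=\sum_il_i\gamma_iK_{b_i}K_{I_i}+tK_m,
\end{equation}
where $t\in\bQ$ is independent of $K$.

In case (1), write $I=(a)$ and solve $L(Y)=0$ for $t$. We find
\[
\hat A(Y)=l\gamma\bigl(\hat A_a\hat A_b-\hat A_mL_aL_b/L_m\bigr),
\]
and the bracket is positive by \eqref{eq:linear}.

In case (2), recall that $Q$ is framed. So the stable tangent bundle of $Y$ is
represented by a bundle of rank $2n+1$, glued from $\Tf W_i'$, $\Tf Z\oplus\bR$
and $TD^{2n+1}$. Since $m>n$, we get $p_m(Y)=0$. Let $K$ be the total Pontrjagin
class in \eqref{eq:genus}. Then $K_m=1$, and $K_{I_i}=0$ because $r\geq2$. Hence
$t=0$. Now \eqref{eq:genus} and linear independence give
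$(\hat A(Y),L(Y))\neq(0,0)$. As $L(Y)=0$, we conclude that $\hat A(Y)\neq0$.
\end{proof}

\subsection{Diffeomorphisms of discs and the range of degrees}

The bounds on $\Gamma$ come from the following result.

\begin{theorem}[Kupers, Randal-Williams]\label{thm:krw}
Let $n\geq3$. The vector space $\pi_k(B\Diff_\partial(D^{2n}))\otimes\bQ$ is
zero if $k\leq\min\{2n-2,4n-10\}$. It has dimension at most one if
\[
k\notin\bigcup_{s\geq2}\,[\,2s(n-2)-1,\ 2s(n-1)+1\,].
\]
\end{theorem}

The first statement is contained in \cite[Theorem A]{KRW}. The second is
\cite[Theorem C]{KRW}, combined with the fibre sequence preceding it, and with
the sharper intervals of \cite{KRW2} that are recorded in the remark following
it.

Linear independence will follow from an estimate. Related series for the
coefficients of $\hat A$ and $L$ were studied by Berglund and Bergstr\"om
\cite{BB}.

\begin{lemma}\label{lem:ratio}
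Let $r\geq 2$ and $b,a_1,\dots,a_r\geq3$. Put $m=b+\sum a_i$ and
$\alpha=\frac1r\sum_i4^{a_i}$. Then $\hat A_b\hat A_I\neq0$ and
\[
\frac45\cdot4^{m+b}\alpha\leq\Bigl|\frac{L_bL_I}{\hat A_b\hat A_I}\Bigr|
\leq\frac98\cdot4^{m+b}\alpha.
\]
\end{lemma}

\begin{proof}
Let $P_q=1+\sum_iq^{-2a_i}z_i$. By the product expansions of $\sinh$ and
$\cosh$, we have $\hat A_I=(2\pi)^{-2(m-b)}A$ and $L_I=(2/\pi)^{2(m-b)}\Lambda$.
Here $A$ and $\Lambda$ are the coefficients of $z_1\cdots z_r$ in
\[
\prod_{q\geq1}P_q^{-1}\qquad\text{and}\qquad\prod_{q\geq1}P_q^{(-1)^{q-1}}.
\]

For $J\subset\{1,\dots,r\}$, consider the coefficient of $\prod_{i\in J}z_i$ in
a product $P_{q_0}^{-1}\prod_{q>q_0}P_q^{\pm1}$. It is a sum over maps
$\nu:J\to\{q_0,q_0+1,\dots\}$ of terms of absolute value at most
$\prod_q|\nu^{-1}(q)|!\cdot\prod_{i\in J}\nu(i)^{-2a_i}$. The constant map $q_0$
contributes the main term $(-1)^{|J|}|J|!\prod_{i\in J}q_0^{-2a_i}$. The maps
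which differ from it in exactly $l$ places contribute at most $\rho^l$ times as
much, where $\rho=\sum_{q>q_0}(q_0/q)^6$. This is because
$\binom{|J|}{l}(|J|-l)!\,l!=|J|!$. So the relative error is at most
$\rho/(1-\rho)$. This is less than $\frac1{50}$ for $q_0=1$ and less than
$\frac18$ for $q_0=2$.

All terms of $A$ have the same sign, so $r!\leq|A|\leq\frac{51}{50}r!$. For
$\Lambda$, multiply out the factor $P_1$. This gives $r$ coefficients with
$q_0=2$ and $|J|=r-1$, and one of the opposite sign with $|J|=r$. Since
$\alpha\geq64$,
\[
\frac78-\frac9{512}\leq\frac{|\Lambda|}{r!\,4^{b-m}\alpha}\leq\frac98.
\]
By \eqref{eq:linear}, $16^{-b}|L_b/\hat A_b|$ lies in $[\frac{31}{32},1]$. The
claim follows because
$(\frac78-\frac9{512})\cdot\frac{31}{32}\cdot\frac{50}{51}>\frac45$.
\end{proof}

\begin{proposition}\label{prop:spheres}
Let $k=4m-2n-1$. The class $\iota_k$ is nonzero on
$\pi_k(\Rric(S^{2n}),ds^2_{2n})$ in each of the following cases.
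\begin{enumerate}
\item[{\rm (1)}] $m\geq4$ and $n=m+1$.
\item[{\rm (2)}] $10\leq n\leq m$, and the interval
$J_n=\bigl[\frac{2m-2}{n-1},\frac{2m-2}{n-2}\bigr]$ contains no integer.
\end{enumerate}
\end{proposition}

\begin{proof}
We verify the hypotheses of Theorem \ref{thm:detection}. In case (1) we have
$k=2n-5$, so $\Gamma=0$ by Theorem \ref{thm:krw}. With $a=\lfloor m/2\rfloor$
and $b=\lceil m/2\rceil$, the tuple $(2a+1,2b+2,b,(a))$ is admissible.

In case (2), note that $k$ lies in the $s$-th interval of Theorem \ref{thm:krw}
exactly when $s+1\in J_n$. So $\dim\Gamma\leq1$. Since $2\notin J_n$, we have
$m>n$. Since $J_n$ has length less than one, $2m-2<(n-1)(n-2)$.

Let $u$ be the odd and $v$ the even element of $\{n,n+1\}$, and put
\[
a_-=\lceil v/4\rceil,\qquad a_+=(u-1)/2,\qquad b=\lceil u/4\rceil+1.
\]
For $n\geq10$ one checks that
\[
a_-\geq3,\qquad b\geq4,\qquad 2b<v,\qquad 3a_-\leq2a_+,\qquad b+2a_-\leq n+1.
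\]
Hence the intervals $[ra_-,ra_+-1]$ with $2\leq r\leq u+1$ cover all integers
from $2a_-$ to $(u^2-3)/2$, and $m-b$ is among them. So we can write
$m-b=a_1+\dots+a_r$ with $2\leq r\leq u+1$,
$a_-\leq a_1\leq\dots\leq a_r\leq a_+$ and $a_1<a_+$. The tuples
\[
(u,v,b,(a_1,a_2,\dots,a_r))\qquad\text{and}\qquad
(u,v,b-1,(a_1+1,a_2,\dots,a_r))
\]
are both admissible of type $(n,m)$. Passing from the first to the second
multiplies $4^{m+b}\alpha$ by at most $\frac14(1+\frac3r)\leq\frac58$. As
$\frac58\cdot\frac98<\frac45$, Lemma \ref{lem:ratio} shows that their vectors
are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $k$ be one of the degrees in question and put $4m=d+k+1$. We claim that
Proposition \ref{prop:spheres} applies to $m$ and some $n$ with $2n<d$.

If $k\leq d-7$, then $m\geq4$ and $2m+2<d$, so we take $n=m+1$.

Suppose that $d-7<k\leq\frac16(d-12)^2$. Then $d\geq22$, and hence
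$k<\frac16(d-10)^2-7$. With $n_0=\lfloor(d-1)/2\rfloor$ we obtain $m\geq n_0$
and
\[
3(2m-2)<\tfrac14(d-4)(d-10)\leq(n_0-1)(n_0-4).
\]
This forces $n_0\geq11$. If $n_0=11$, then $m\in\{11,12\}$ and $n=10$ works. If
$n_0\geq12$, consider the adjacent intervals $J_{n_0}$, $J_{n_0-1}$,
$J_{n_0-2}$. Their total length is less than one, so one of them contains no
integer.

For the range in (3), put $x=2m-2$ and fix a small $\delta>0$. There are
$\delta\sqrt x+O(1)$ integers $n$ between $(1+\delta)\sqrt x$ and
$(1+2\delta)\sqrt x$. The union of their intervals $J_n$ contains at most
$\delta\sqrt x/(1+\delta)^2+O(1)$ integers. An integer lies in two of the
intervals only if it divides $x$, and $x$ has $o(\sqrt x)$ divisors. So for large
$m$, one of these intervals contains no integer. Now $m>d/4$, and
$k\leq(\frac12-\varepsilon)d^2$ gives $4x\leq(1-2\varepsilon)d^2+2d$. If $\delta$
is small in terms of $\varepsilon$ and $d$ is large, then $10\leq n\leq m$ and
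$2n<d$. This proves the claim.

Applying Theorem \ref{thm:suspension} to $S^{2n+1},\dots,S^{d-1}$ in turn, we see
that $\iota_{k+1}$ is nonzero on $\pi_{k+1}(\Rric(S^{d-1}),ds^2_{d-1})$. Choose
such an element for each $k$. Together they give a pointed map
$\bigvee_kS^{k+1}\to\Rric(S^{d-1})$.

On the connected $H$-space $\Omega\bigvee_kS^{k+1}$, the classes
$\Omega\iota_{k+1}$ are primitive, of distinct degrees, and nonzero on homotopy
groups. Linearly independent primitive classes generate a free
graded-commutative algebra. Now apply Theorem \ref{thm:suspension} for $M$ to
finite skeleta of this loop space. One sufficiently large skeleton gives (1).
Every nonzero polynomial in the classes $\Omega\iota_{k+1}$ is nonzero on some
skeleton, which gives (2). The claim covers both ranges, so (3) follows as well.
\end{proof}

\end{document}
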